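# An Online Algorithm for Dynamic All-Pairs Shortest Paths in Planar Digraphs with $\tilde O(n^{3/5})$ Time per Operation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study exact distance queries in a weighted planar digraph whose edge weights change online. Since the work of Fakcharoenphol and Rao [FOCS'01] and Klein [SODA'05], the best known bound has been $\tilde O(n^{2/3})$ time per update and query. Das, Probst Gutenberg and Wulff-Nilsen reached $\tilde O(\sqrt n)$ when the updates are known in advance or only decrease weights, and left the general problem open.

We give a fully dynamic online algorithm with $\tilde O(n^{3/5})$ amortized update time, $\tilde O(n^{3/5})$ worst-case query time and near-linear preprocessing. It handles arbitrary nonnegative real weights and uses randomness only to break ties. Its core is a data structure that maintains the dense distance graph of an $r$-vertex piece under online updates in $\tilde O(r^{3/4})$ amortized time.

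## 1 Introduction

In the planar dynamic All-Pairs Shortest Paths (APSP) problem, the input is an embedded planar digraph $G$ with $n$ vertices and weights in $[0,\infty]$. An update assigns a new weight to an edge, and a query asks for the current distance between two vertices. Infinite weights allow edges to be removed and restored. We write $\tilde O(\cdot)$ to suppress factors polylogarithmic in $n$.

The classical data structures [FR06, Kle05] take $\tilde O(n^{2/3})$ time per operation. Under the OMv conjecture, $O(n^{1/2-\epsilon})$ is impossible [AD16]. Das, Probst Gutenberg and Wulff-Nilsen [DPW22] obtained $\tilde O(\sqrt n)$ for offline updates and for online weight decreases. For general online updates the exponent has remained $2/3$; see the recent summary in [KW26].

**Research Question 1.** *Can online planar APSP be solved in $O(n^{2/3-\epsilon})$ time per operation?*

The exponent $2/3$ comes from a simple balance. The graph is divided into $O(n/r)$ pieces, each with $O(r)$ vertices and $O(\sqrt r)$ boundary vertices. Every piece stores its *dense distance graph* (DDG), the matrix of distances between its boundary vertices. A query runs the FR-Dijkstra algorithm [FR06] on these matrices in time $\tilde O(n/\sqrt r)$. An update recomputes one DDG in time $\tilde O(r)$.

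As shown in [DPW22], a weight decrease does not require recomputation, because all improved paths use the updated edge. A weight increase is harder. The paths that used the edge may be replaced by many unrelated paths, none of which was shortest before.

**Research Question 2.** *Can a DDG be maintained under online weight increases polynomially faster than by recomputation?*

## 2 Contributions

We answer both questions affirmatively.

**Theorem 2.1 (Online dynamic APSP).** *There is an online data structure for planar dynamic APSP with preprocessing time $\tilde O(n)$, amortized update time $\tilde O(n^{3/5})$ and worst-case query time $\tilde O(n^{3/5})$. The guarantees hold with high probability over any polynomial number of operations, even if the operations depend on earlier answers.*

**Remark.** For every $r\le n$ we obtain update time $\tilde O(r^{3/4})$ and query time $\tilde O(n/\sqrt r)$. The theorem takes $r=n^{4/5}$. Whether $\tilde O(\sqrt n)$ can be achieved online remains open.

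Theorem 2.1 follows from a result on DDGs. The recursive decomposition is described in Lemma 4.1.

**Theorem 2.2 (Online dynamic DDG).** *For a recursive decomposition of $G$ into pieces of size at most $\tilde O(r)$, the DDGs of all pieces can be maintained online with preprocessing time $\tilde O(n)$ and amortized update time $\tilde O(r^{3/4})$. Any entry can be read in worst-case time $\tilde O(1)$. The guarantees hold with high probability.*

**Conceptual Contribution.** The main task is to combine two DDGs with $k$ boundary vertices while edges are deleted. A shortest path may cross their separator many times, so this operation is not a product of Monge matrices. We use three ideas.

- We glue the separator in blocks of $\sqrt k$ edges. All distances inside a block can then be recomputed after every deletion.
- We divide the targets into groups of at most $\sqrt k$. In each group, a separator vertex that is beaten on every target inherits a value from a vertex that beats it. This restores the Monge property wherever a shortest path can occur.
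- The optimal separator vertices are described by staircases, whose steps we find lazily and store. One deletion may reveal many steps. We prove that, apart from steps that are cheap to recompute, it destroys only $\tilde O(k)$ per block.

## 3 Related Work

**Dynamic Shortest Paths in Planar Graphs.** The closest work is [DPW22]. From it we take the view of a DDG as a data structure, the treatment of weight decreases by intervals, and the reduction from the fully dynamic problem to the decremental one. Appendix C reproves that reduction in our notation. The decremental structure is our contribution.

Logarithmic improvements and extensions of the classical bound appear in [KMNS12, GK18], and the single-source problem is treated in [CK20]. Faster algorithms are known for weaker queries. Reachability in a fixed embedding takes $\tilde O(\sqrt n)$ time [DS07], and reachability under arbitrary planarity-preserving updates takes $O(n^{0.664})$ [KW26]. Approximate undirected distances take $n^{o(1)}$ [FGPP24].

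**Dynamic Shortest Paths in General Graphs.** We bound the number of objects created by counting how many one deletion can destroy. This style of analysis follows Demetrescu and Italiano [DI04].

**Static Planar Graphs and Monge Matrices.** Exact static oracles can now be built in almost linear time [MP26]. Splitting a Monge product along its middle index, with a staircase separating the two halves, appears in [Tis15, GGK24]. We also use trees of lower envelopes [KMNS12], the interval structure of planar shortest path trees and Voronoi cells [Kle05, Cab17], and homology labels on edges [EN11].

## 4 Preliminaries

Reals are added, subtracted and compared in constant time. The statements of this section are proved in Appendices A and B.

**Weights.** A finite weight $w$ is represented by $(0,w,\xi)$ and an infinite weight by $(1,0,\xi)$. Here $\xi$ is drawn uniformly from $\{1,\dots,n^c\}$ at every assignment, for a large constant $c$. Triples are compared lexicographically. To *delete* an edge is to make its weight infinite; it stays in the drawing.

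Fix a sequence of operations. By the isolation lemma [MVV87], with high probability shortest paths are unique in all the polynomially many graphs we consider. We assume this throughout. Correct answers do not depend on the values $\xi$, so the same failure bound holds for adaptively chosen operations.

**Pieces.** A *piece* is a digraph drawn in the plane outside $O(1)$ disjoint disks, its *holes*. Its *ports* are vertices of degree one on the boundaries of the holes. An *in-port* has an outgoing edge and an *out-port* has an incoming edge. Without its ports, a piece is strongly connected. Its DDG is the matrix $D$ of distances from in-ports (rows) to out-ports (columns).

**Lemma 4.1.** *Given $r$, in time $\tilde O(n)$ one can construct a plane digraph $\hat G$ and a forest $\mathcal R$ of $O(n/r)$ binary trees of pieces, of depth $O(\log n)$, such that:*

1. *$\hat G$ is the disjoint union of the roots together with* gluing edges*, which lead from out-ports to in-ports. Each non-leaf piece arises from its children in the same way, with gluing edges lying side by side along $O(1)$ curves. Leaves have size $\tilde O(1)$.*
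2. *Every vertex and edge of $G$ has a representative in a leaf. Distances between representatives equal distances in $G$, for all weights.*
3. *In each tree, the squared numbers of ports of the pieces sum to $\tilde O(r)$.*

**Classes.** Choose a base point on each hole, and join the base points to infinity by disjoint *cut curves*. Infinity counts as one more hole, without ports. Starting at the base point, number the in-ports of a hole clockwise and its out-ports counterclockwise.

On a single hole, $x$ *precedes* $y$ if it is met first when going clockwise from the base point. In the matrix of that hole, the *diagonal* separates the entries $(x,y)$ in which $x$ precedes $y$ from the others.

The *class* of a curve is the vector of its signed numbers of crossings with the cut curves. Classes add along paths. With every distance we store these numbers for the cut curves of the piece and of its $O(\log n)$ ancestors.

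In the analysis we sometimes add two tiny holes, one on each side of an edge $e$. The resulting finer class is the *$e$-class*. It determines whether a simple path uses $e$.

Write $\iota(\pi,\pi')$ for the signed number of crossings of two curves. If shortest paths $a\to b$ and $a'\to b'$ have $\iota\ne0$, then they meet, and hence
$$D(a,b')+D(a',b)\le D(a,b)+D(a',b').\tag{1}$$

**Fact 4.2.**

*(a) For port-to-port curves with distinct ends, $\iota$ depends only on their classes and the order of their ends on each hole, and is computable in constant time. It changes by $\pm1$ when an end of one curve passes an end of the other. Two curves of one class between distinct holes have $\iota=0$ exactly when their starts and their ends are in the same order. On a single hole the same holds if both starts precede both ends.*

*(b) List a family of pairwise non-crossing paths between two distinct holes in their order along either hole. Then each class occupies an interval of the list. This also holds along any row or column of a hole-to-hole distance matrix, on either side of the diagonal. Any two classes in such a matrix differ by $O(1)$ in each coordinate.*

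*(c) Two shortest paths between distinct holes do not cross if they have the same class and their starts and ends are in the same order.*

By (b), a rectangle that avoids the diagonal and has one class at its four corners has that class throughout. Each row and column has $O(1)$ changes of class. This gives a count that we use repeatedly:

> $(*)$ When a $k\times k'$ matrix is tiled by $\sigma\times\sigma'$ rectangles, all but $O(k/\sigma+k'/\sigma')$ of them avoid the diagonal and have constant class. The same holds for $e$-classes.

**Lemma 4.3 (FR-Dijkstra; see [FR06, KMNS12, GK18]).** *Consider a union of DDGs, or submatrices of DDGs, with $N$ ports in total and $\tilde O(N)$ further edges. Distances from or to a set of vertices with given initial labels can be computed with $\tilde O(N)$ time and entry queries.*

Suppose every piece in the subtree of $P$ has at most $k$ ports, and $e$ is an edge in one of its leaves. Apply Lemma 4.3 to that leaf, the siblings along the path from the leaf to $P$, and the gluing edges. In time $\tilde O(k)$ this gives the distances $a(x)$ from the in-ports of $P$ to the tail of $e$, and $b(y)$ from its head to the out-ports.

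**Lemma 4.4 (Bands).** *Let $\lambda$ be at most the weight of $e$. In each row of a hole-to-hole matrix, the entries with $a(x)+\lambda+b(y)\le D(x,y)$ form a cyclic interval. Given $a$ and $b$, all these intervals can be found with $\tilde O(k)$ time and entry queries.*

When $\lambda$ is the current weight, these are the entries whose paths use $e$. We call them the *band* of $e$.

**Lemma 4.5 (Tables).** *Consider a $k\times k'$ or $k'\times k$ hole-to-hole matrix, with $k'\le k$, under $t$ edge deletions. Suppose we receive the band of each edge just before its deletion, and have an oracle for the current entries. With $\tilde O(kk'+tk)$ total time and oracle calls, we can maintain a* table *that returns any entry in worst-case time $\tilde O(1)$ without the oracle.*

## 5 Online Decremental DDG

This section proves the following theorem. Appendix C derives Theorems 2.1 and 2.2 from it.

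**Theorem 5.1.** *Tables for the DDGs of all pieces in one tree of $\mathcal R$ can be initialized and maintained under $t$ online deletions in total time $\tilde O(r+tr^{3/4})$.*

### 5.1 The Data Structure

**Preliminaries.** Fix a non-leaf piece $P$. Let $k$ be twice the largest number of ports of a piece in its subtree, and let $m=\lceil\sqrt k\rceil$.

The gluing edges of $P$ come in opposite pairs (Appendix A). Let $H_0$ consist of the two children and one such pair. Each entry of its DDG is obtained from at most two entries of the children.

Cover the remaining gluing edges by $O(1)$ thin disks, which we call *slits* and regard as holes. Divide each slit into *blocks* of at most $m$ consecutive edges. Adding the blocks in order along the slits gives pieces $H_0,H_1,\dots,H_\ell=P$, with $\ell=O(\sqrt k)$. In $H_j$ a slit covers only its unglued edges. When adding block $j$, we regard its part of the slit as a separate hole $F_j$ of $H_{j-1}$.

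Only $O(1)$ cut curves need to be tracked for all these pieces. Put the base point of a slit at the end glued last. Route the cut curve of $F_j$ beside the rest of the slit, and then beside the slit's cut curve. A path's crossing numbers with these two curves differ only by a term determined by its ends.

The main work is the following lemma, proved in Sections 5.2–5.4.

**Lemma 5.2 (One block).** *Let $H$ be a piece with at most $k$ ports, and let $F$ be a hole with at most $2m$ ports. Let $H^+$ arise by drawing, inside $F$, non-crossing* block edges *that match its out-ports to its in-ports. Suppose $H$ undergoes $t$ deletions, and tables and bands are available for all its matrices with an end on $F$. There is a data structure with the following operations.*

1. *Initially and after each deletion, it reports the entries of $H^+$ whose shortest paths use a block edge, as $O(1)$ intervals per row. This takes $\tilde O(k)$ calls to an oracle for the other entries of $H$.*
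2. *On request, it returns the value of a reported entry, without calling that oracle.*

*With $q$ requests, its total time is $\tilde O(km+tk+q)$.*

**Initialization and Updates.** We process pieces bottom-up, and within $P$ we process $j=1,\dots,\ell$ in order. For every row we keep a segment tree that returns the most recently inserted interval containing a given column. These trees are emptied before each pass.

When we reach block $j$, the trees contain the intervals reported by earlier blocks. They provide an oracle for $H_{j-1}$: find the last block that reported the entry and request its value, or use $H_0$ if there is none.

We compute the bands of the deleted edge in $H_{j-1}$ from the old tables, using Lemmas 4.3 and 4.4. Next we update the tables with an end on $F_j$ by Lemma 4.5. We then run operation 1 for block $j$ and insert its intervals. After the last block we update the table of $P$ in the same way.

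**Running Time.** Each block takes $\tilde O(km+tk)$ time and oracle calls, apart from the requests it serves. The table of $P$ takes $\tilde O(k^2+tk)$. An oracle call makes at most one request, and a request makes no oracle call. Hence $P$ costs $\tilde O(k^2+tk^{3/2})$.

By Lemma 4.1 and the depth bound, the values $k^2$ sum to $\tilde O(r)$. A deletion affects $O(\log n)$ pieces, each with $k=\tilde O(\sqrt r)$. This proves Theorem 5.1, given Lemma 5.2.

### 5.2 The Geometry of a Block

Fix holes $f,g\ne F$. *Rows* are the in-ports of $f$, *columns* are the out-ports of $g$, and *sites* are the in-ports of $F$. If $f=g$, we treat only entries whose row precedes their column. The others are handled in the mirror image.

Write $D$ for distances in $H$ and $d$ for distances in $H^+$. A *ray* is a shortest path in $H$ from a site to a column. Put $\Phi(x,v,y)=d(x,v)+D(v,y)$. Then
$$d(x,y)=\min\{D(x,y),\ \min_v\Phi(x,v,y)\}.$$

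The shortest path in $H^+$ from a row $x$ to a site $v$ is the *prefix* $\pi(x,v)$. It begins with a *first leg* in $H$, ending at an out-port of $F$ called its *gate*. It continues with block edges and *chords*, which are shortest paths in $H$ between ports of $F$.

**Owners.** Let $J$ be a dyadic interval of at most $m$ columns. If $f=g$, we consider only rows that precede its first column. Define
$$E(u,v)=\max_{y\in J}\big(D(u,y)-D(v,y)\big),\qquad A(x,v)=\min_u\big(d(x,u)+E(u,v)\big).$$
The minimizing site $u$ is the *owner* of $v$ in row $x$. All these notions depend on $J$.

With high probability owners are unique. Indeed, of two distinct prefixes from $x$, one avoids the last block edge of the other. Since $E$ does not depend on block edges, a tie determines the value $\xi$ of that edge from all other weights. A union bound finishes the argument.

If $u$ owns $v$, then for all $y\in J$,
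$$\Phi(x,u,y)\le A(x,v)+D(v,y)\le\Phi(x,v,y),\tag{2}$$
and the second inequality is strict when $u\ne v$. Since $E$ satisfies the triangle inequality, every owner owns itself. Equivalently, it beats each other site, in terms of $\Phi$, on some column of $J$.

**Regular Sites.** Let $\gamma_v$ be the ray from $v$ to the first column of $J$. These rays form a tree. Pull them apart slightly, and write $u\prec v$ if $\gamma_u$ then ends before $\gamma_v$.

A site is *regular* if all its rays into $J$ have one class, which we call its class. By Fact 4.2, the order $\prec$ agrees with $<$ within a class. If all sites are regular, each class is an interval in both orders.

For regular sites $u\prec v$ and columns $y<y'$ in $J$, the rays $u\to y'$ and $v\to y$ have $\iota\ne0$. By (1), $D(u,y)-D(v,y)$ is nondecreasing in $y$. So $E(u,v)$ is attained at the last column, and $E(v,u)$ at the first.

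Thus $E$ is additive along monotone sequences of regular sites, and $E(u,v)+E(v,u)\ge0$. Summing over the gaps between consecutive sites gives
$$E(u,v)+E(u',v')\le E(u,v')+E(u',v)\qquad(u\preceq u',\ v\preceq v').\tag{3}$$
Among regular sites, the owner of $v$ is therefore nondecreasing in $v$. By additivity, an interval of sites has at most one owner weakly to its left and at most one weakly to its right.

**Chords and First Legs.** A chord $p\to z$, closed up inside $F$, separates one of the two open arcs of $F$ between $p$ and $z$ from $g$. It *covers* the sites on that arc. It meets all their rays, and has $\iota=0$ with the rays of the sites on the other arc. Exchanging paths at a meeting point shows that a covered site $v$ satisfies
$$E(p,v)\le D(p,z)-D(v,z).\tag{4}$$
If the chord lies on a prefix from $x$, then $d(x,p)+E(p,v)\le d(x,z)-D(v,z)\le d(x,v)$. Hence **no chord on a prefix from $x$ covers an owner in row $x$**, for any $J$.

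A site $v$ is *free* in row $x$ if $\gamma_v$ has $\iota=0$ with every first leg from $x$. For two sites of one class, their crossing numbers with a first leg differ exactly when its gate lies between them. So the free sites of a class form an interval whose span on $F$ contains no gate.

Call $v$ *relevant* in row $x$ if it is the last site on the shortest path in $H^+$ from $x$ to some $y\in J$. A relevant site owns itself. If it is regular, it is also free, since its ray to $y$ and the first legs are disjoint parts of one shortest path tree.

**Winding.** Let $\Gamma(x,v)$ be $\pi(x,v)$ followed by $\gamma_v$. If $f\neq g$, the cut curves of $f$ and $g$ together form an arc between these holes. The *winding* $\omega(x,v)$ is the signed number of crossings of $\Gamma(x,v)$ with this arc. If $f=g$, set $\omega=0$. Fill in the other holes. With suitable signs, Fact 4.2(a) gives, for $x<x'$ and $u\ne u'$,
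$$\iota\big(\Gamma(x,u),\Gamma(x',u')\big)=\omega(x',u')-\omega(x,u)-[u'\prec u].\tag{5}$$

Let $u\prec u'$ be free owners in the same row. Their prefixes do not cross, and each has $\iota=0$ with the other's ray. So (5) vanishes for one way of pulling their common start apart. This yields
$$\omega(x,u)-\omega(x,u')\in\{0,1\}.\tag{6}$$

**Lemma 5.3 (Exchange).** *Let $x\ne x'$ and $u\ne u'$, with $\iota(\Gamma(x,u),\Gamma(x',u'))\ne0$. Suppose the first leg of each of these curves has $\iota=0$ with the ray of the other. Then:*

*(a) $A(x,u')+A(x',u)\le d(x,u)+d(x',u')$.*

*(b) No site is owned by $u$ in row $x$ and by $u'$ in row $x'$.*

*Proof.* We show that, up to exchanging the two curves, some site $p$ satisfies
$$d(x,p)+E(p,u')+d(x',u)\le d(x,u)+d(x',u').\tag{7}$$
If the prefixes meet, take $p=u'$ and exchange them at a common vertex. Otherwise one prefix has $\iota\ne0$ with the other ray. Its first leg contributes nothing, so we may assume that a chord $p\to z$ of $\pi(x,u)$ covers $u'$. Now (7) follows from (4) and
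$$d(x',u)\le d(x',u')+D(u',z)+d(z,u),\qquad d(x,u)=d(x,p)+D(p,z)+d(z,u).$$

Part (a) is immediate from (7). For (b), suppose $v$ has these two owners, and add $E(u',v)+E(u,v)$ to (7). The right side becomes $A(x,v)+A(x',v)$. The left side is strictly larger than this, because $u$ does not own $v$ in row $x'$. ∎

**Corollary 5.4.** *Let $K$ be a set of sites and let $x<x'$. Suppose that $K$ and its owners in these rows are regular and of one class, that the owners' curves have one winding, and that their first legs have $\iota=0$ with all the owners' rays. Then the owner of each $v\in K$ does not decrease from row $x$ to row $x'$, and*
$$A(x,v)+A(x',v')\le A(x,v')+A(x',v)\qquad(v<v'\text{ in }K).$$

*Proof.* The first claim follows from (5) and Lemma 5.3(b). Let $u$ own $v'$ in row $x$, and let $u'$ own $v$ in row $x'$. If $u\le u'$, use (3). Otherwise (5) is nonzero. Combine Lemma 5.3(a) with $A(x,v)\le A(x,u')+E(u',v)$ and $A(x',v')\le A(x',u)+E(u,v')$. ∎

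### 5.3 The Data Structure for a Block

We first describe what is recomputed in every *version*, that is, initially and after each deletion. It takes time $\tilde O(k+m^2)=\tilde O(k)$.

We use a standard fact about lower envelopes [SA95]. Suppose every difference of two among $s$ functions has $O(1)$ known monotone pieces. Then their envelope has $\tilde O(s)$ pieces and is found with $\tilde O(s)$ evaluations, by merging and binary search.

**Computing Prefixes.** Compute all distances in $H^+$ between ports of $F$ by $O(m)$ applications of Lemma 4.3.

Let $\rho,\rho'$ be out-ports of $F$. On an interval of rows where the paths to each have constant class, $D(x,\rho)-D(x,\rho')$ is monotone. Indeed, the two ways of matching rows $x<x'$ to $\rho,\rho'$ have crossing numbers that differ by one and do not depend on $x,x'$. Thus (1) applies to one fixed matching.

For each site $v$, compute the envelope $d(x,v)=\min_\rho(D(x,\rho)+d(\rho,v))$. This gives prefix lengths and gates in time $\tilde O(1)$.

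For sites $u,v$, put $\Delta(x)=d(x,u)-d(x,v)$. Take four rows $x_1,\dots,x_4$ in cyclic order. By planarity, a prefix to $u$ from some $x_i\in\{x_1,x_3\}$ meets a prefix to $v$ from some $x_j\in\{x_2,x_4\}$. Exchanging them gives $\Delta(x_j)\le\Delta(x_i)$. Hence $\Delta$ is monotone on both arcs between a minimum and a maximum.

To locate these extremes, fix $v$. Cut the rows into $\tilde O(m)$ intervals on which the gate of $v$ and the classes of all paths in $H$ to $F$ are constant. Each $D(x,\rho)-d(x,v)$ is monotone on each interval, so every $\Delta$ has a minimum at an interval end. One application of Lemma 4.3, from these rows with labels $-d(x,v)$, finds a minimum for every $u$. Maxima come from exchanging $u$ and $v$.

**Groups and Strips.** Partition the columns into $\tilde O(m)$ dyadic *groups* $J$, of length at most $m$, for which all sites are regular. This is possible because each site has $O(1)$ changes of class.

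For each group, build a balanced tree over the sites in the order $\prec$. At each tree node store the envelopes of $\Phi(\cdot,u,y)$, over its sites $u$, for the first and last column $y$. This costs $\tilde O(m)$ per group. Two range minima now give any value $A(x,v)$ and its owner in time $\tilde O(1)$.

Partition the rows into $O(m)$ *strips* of length at most $m$ on which the following are constant: the classes of the paths in $H$ to $F$, the set of gates, and each site's winding. Each port causes $O(1)$ breaks:

- For classes, this is Fact 4.2(b).
- The prefixes to a site form a plane tree. Its winding changes only between two consecutive prefixes that enclose $g$, regardless of $J$.
- The rows having $\rho$ as a gate form a cyclic interval. Two first legs to $\rho$ merge and cut off a part of the plane avoiding $F$. The shortest paths to $\rho$ from rows in that part use no block edge.

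**Tiles and Windows.** A *tile* $I\times J$ is the product of a strip and a group. The *signature* of an entry records whether its shortest path uses a block edge, its class in $H^+$, and the class of its last maximal subpath in $H$. There are $O(1)$ signatures.

Along a row or column, each signature occupies an interval, and within it the last site is nondecreasing. To see this, take two paths with one signature in the common shortest path tree. They bound a region containing the intermediate paths and no hole of $H^+$. If both avoid the block, the region also avoids $F$. Otherwise their last rays and an arc of $F$ bound a region without holes. The intermediate paths end in this region and cannot cross the two rays, so their last rays lie in it, in order.

Compute the signatures at all tile corners from the envelopes and $\tilde O(k)$ oracle calls. A tile is *special* if it meets the diagonal or its corners have different signatures. Each of the $\tilde O(m)$ grid lines has $O(1)$ changes, so there are $\tilde O(m)$ special tiles. We assign *windows*, which are intervals of sites, as follows.

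- A special tile has one window for each class, consisting of its free sites. These are the same for all rows of the tile.
- A non-special tile whose paths avoid the block has no window.
- Any other tile has one window $\Omega$, running from the last site of its first corner to the last site of the opposite corner.

In the third case both ends of $\Omega$ are free, and hence all of $\Omega$ is free. Every owner lies in $\Omega$. Indeed, a site before $\Omega$ loses to the winner at the first column of $J$, and therefore loses to it throughout $J$. Sites after $\Omega$ are symmetric.

In this case the length of $\Omega$ is at most one plus the movement of the last site along two sides of the tile. This movement sums to $O(m)$ on each grid line. Thus **all windows together have length $\tilde O(m^2)$**, measured in ports.

**Regions.** Fix a tile $I\times J$, a window $\Omega$ and an integer $\omega$. We use the $O(1)$ values of $\omega$ near the winding of one shortest path from $f$ to $g$ in $H^+$. By Fact 4.2(b), these include the windings of all such paths.

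Suppose $v\in\Omega$ has an owner $u\notin\Omega$ in some row $x'\in I$. We *exclude* the cell $(x',v)$. We also exclude every $(x,v)$ for which formula (5) is nonzero when applied to $\Gamma(x',u)$ and a curve of winding $\omega$ from $x$ ending with $\gamma_v$. The *region* consists of the non-excluded cells of $I\times\Omega$ whose owner has winding $\omega$.

**Lemma 5.5.** *A region meets every row and every site in an interval. If $v$ is relevant in row $x$, then $(x,v)$ belongs to a region.*

*Proof.* In a row $x'$, the sites with owners outside $\Omega$ form an initial and a final interval of $\Omega$, each with one owner. Formula (5) takes different values for $x<x'$ and for $x>x'$. So each such interval is excluded in row $x'$ and in all rows on one or both sides of it.

The remaining cells therefore meet rows and sites in intervals, and their owners are in $\Omega$. Along a row, the owner's winding is monotone by (6). For a fixed site, it is monotone by (5) and Lemma 5.3(b), together with the constancy of each site's winding on the strip. This proves the first claim.

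Let $v$ be relevant in row $x$, for the column $y$, and take $\omega=\omega(x,v)$. Then $v$ lies in a window and owns itself. Suppose $(x,v)$ is excluded because of $x'$ and $u$. Since $v$ is free in row $x'$, Lemma 5.3(b) forces the first leg of $\pi(x,v)$ to have $\iota\ne0$ with $\gamma_u$, and hence with the ray $u\to y$. Let $\rho$ be its gate. Then
$$D(x,y)+D(u,\rho)\le D(x,\rho)+D(u,y),$$
$$d(x',v)\le d(x',u)+D(u,\rho)+d(x,v)-D(x,\rho).$$
Add these and use $\Phi(x',u,y)<\Phi(x',v,y)$. We get $D(x,y)<\Phi(x,v,y)$, contradicting relevance. ∎

Exclusions occur only in special tiles. There we find them row by row using binary search, in time $\tilde O(m)$ per tile. Each excluded rectangle contains a corner of $I\times\Omega$, so prefix maxima represent their union. Any row or site interval of a region can then be found in time $\tilde O(1)$.

**Queries.** Number all ports of $F$ clockwise. A *node* $K$ is a dyadic interval of these ports; we also write $K$ for its set of sites. For a given region, $K$ is *active* in row $x$ if it lies within the span of the region in that row. Its active rows form an interval, and its children are active whenever it is.

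Let $\operatorname{best}(K,x,y)$ be the first $v\in K$ minimizing $A(x,v)+D(v,y)$. To answer a request $(x,y)$, cover row $x$ of each region of the tile by $O(\log m)$ nodes. Evaluate best on each, and return the smallest value $\Phi(x,u,y)$ among the owners of the resulting sites. By (2) and Lemma 5.5, this is at least $d(x,y)$, with equality if the shortest path uses a block edge.

Comparing with $D(x,y)$ gives the signature of any entry. Operation 1 of Lemma 5.2 is thus implemented by $O(1)$ binary searches in each row.

**Finding the Best Site Efficiently.** Consider a node with sites in both children. The columns for which best lies in the left child form an initial interval of $J$. Call its length the *split* $s(x)$. By Corollary 5.4, $s$ is nonincreasing on the active rows. A *step* is a pair of active rows $x,x+1$ with $s(x)>s(x+1)$.

Knowing $s(x)$ reduces an evaluation to one child. Conversely, $s(x)$ can be computed with $O(\log m)$ evaluations at the children.

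For each pair $(J,K)$ we keep a dictionary of *records* of steps, **which is retained across deletions**. For both rows of its step, a record stores the split, together with the best sites and their values at the columns next to the split. It is *valid* if:

- since its creation, no deleted edge lay on a ray from $K$ into $J$; and
- the stored sites still have their stored values.

The first condition is checked using a segment tree of timestamps for each node. Updating these trees from the band takes $\tilde O(m)$ time. Under that condition, all values $A(x,v)+D(v,y)$ on $K\times J$ can only have increased. So a valid record gives the correct current splits.

To find $s(x)$, first compute the splits in the first and last active rows, unless this was already done in the current version. Find the nearest known splits at or before and at or after $x$, discarding invalid records encountered. If they agree, we are done. Otherwise binary search between them finds a new step. We record it and repeat.

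Each evaluation descends into only one child, apart from the evaluations used to compute splits. There are $\tilde O(m^2)$ first and last active rows per version. Hence the total time is
$$\tilde O\big((t+1)k+q+\text{number of records created}\big).\tag{8}$$

### 5.4 Counting the Records

It remains to show that $\tilde O(km+tk)$ records are created. The definitions below are used only in the analysis.

**Certificates.** A *certificate* is a triple $(J,K,x)$, taken at a time when $K$ is active in row $x$ and has at least two owners. It is *alive* until an edge is deleted from the prefix of one of these owners, or from a ray into $J$ starting at an owner or a site of $K$.

While it is alive, its owners and the values $A(x,K)$ stay the same, since all competing values can only increase. Its sites and owners also remain regular and of one class.

If two consecutive sites $v<v'$ of $K$ have owners $a<b$, then additivity of $E$ gives
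$$a\le v<v'\le b.\tag{9}$$
A certificate *straddles* a gap between consecutive ports if it has owners on both sides.

**Lemma 5.6 (Chains).** *The alive certificates of one row split into $\tilde O(1)$ chains. In a chain, every owner of an earlier certificate is at most every owner of a later one. Consequently there are $\tilde O(m)$ such certificates, and each gap is straddled by $\tilde O(1)$ of them.*

*Proof.* Fix $|J|$, the dyadic length of $K$, and the class. Sort by $J$ and then by $K$. For equal $J$, use (3) and uniqueness of owners.

Suppose $J<J'$, that $b$ is an owner for $J$, and that $a<b$ is an owner for $J'$. Then $b$ beats $a$ at some $y\in J$, while $a$ beats $b$ at some $y'\in J'$. The rays $b\to y$ and $a\to y'$ have one class and opposite orders. This contradicts (1). ∎

The proof works with any vector of site weights in place of $d(x,\cdot)$.

**Lemma 5.7 (Colours).** *Fix a row $x$. Let $S$ be a set of sites, each an owner in row $x$ for some $J$, whose gates lie outside the span of $S$. Colour a site red according to one of these rules, and blue otherwise:*

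1. *its prefix contains a given edge $e$ of $H$;*
2. *its gate lies in a given interval of ports.*

*Then the colour changes $O(1)$ times along $S$.*

*Proof.* Under the first rule, if $e$ lies on a chord of a prefix, remove the starting site of that chord from $S$. There is at most one such site. We show that no four remaining sites alternate in colour.

Suppose they do. Join the two red sites by their path in the undirected prefix tree. Close it with an arc running just outside $F$, within the span of $S$. Do the same for the blue sites. The two arcs cross once.

Under the first rule the tree paths are disjoint. Under the second they can overlap only in the first legs, where they can be pulled apart because their gates do not interleave.

It remains to count crossings of a tree path with the other arc. Modulo two, the path is the sum of two prefixes. After cancelling their common legs, no chord starts at a site of the other colour among our four. The first legs end outside the span. Each chord has both or neither of its ends strictly between the two sites of the other colour, since otherwise it would cover one of them. So the number of crossings is even.

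We have obtained two closed plane curves with an odd number of crossings, which is impossible. ∎

**Routine Steps.** The *segments* of row $x$ are the maximal dyadic intervals of ports that contain no gate of $x$. They are constant on a strip. The *scope* of a site $u$ is the largest dyadic interval containing $u$ but not the gate of $\pi(x,u)$. Thus that gate lies in the dyadic sibling of the scope.

A step is *routine* if one of the following holds:

1. in one of its rows, $K$ has a single owner;
2. the owner of the first or last site of $K$ changes segment between its two rows;
3. in one of its rows, the owners do not all have the same segment and the same scope.

**Lemma 5.8.** *Each version has $\tilde O(k)$ routine steps.*

*Proof.* Fix a region and a node $K$. Owners are monotone along the active rows by Corollary 5.4. The rows with a single owner therefore form $O(|K|)$ intervals: one where it lies left of $K$, one where it lies right of $K$, and one for each site of $K$. Within each interval the vectors $A(x,K)$ differ by constants, so there is no step. This gives $O(|K|)$ steps of type 1.

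A window meets $O(\log m)$ segments, giving $O(\log m)$ steps of type 2 per node. Summing over nodes and windows gives $\tilde O(m^2)$ steps of these two types.

For type 3, fix a row and a class. Let $S$ contain the owners of all its current certificates of that class, over all groups. They are free, so their span contains no gate. It therefore meets $O(\log m)$ segments.

The dyadic parent of a scope meets this span without being contained in it. There are $O(\log m)$ such intervals. Apply Lemma 5.7 with the second rule to each of them. It follows that the scope changes $O(\log m)$ times along $S$.

A certificate responsible for a step of type 3 thus straddles one of $O(\log m)$ gaps. By Lemma 5.6 there are $\tilde O(1)$ such certificates per row. ∎

**Durable Records.** Call a record *durable* if its step was not routine at creation. Both its rows give certificates, and we call it alive while both are alive. An alive record is valid, so it is neither discarded nor created again. Each certificate belongs to at most two alive records.

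**Lemma 5.9.** *At any time, a pair $(J,K)$ has $\tilde O(|J|)$ alive durable records.*

*Proof.* At creation, all owners of such a record lay in one segment. By (9) this segment meets $K$. Since $K$ contained no gate, the segment contains $K$. This leaves $O(\log m)$ possibilities.

Fix one of them. The owners of the corresponding records have the class of $K$. Each has its gate outside the segment, and its first leg has $\iota=0$ with its own ray. So that first leg has $\iota=0$ with all these owners' rays.

Compare the owners of one site of $K$ in two of these rows. If they are distinct, Lemma 5.3(b) and (5) show that their windings differ by at most one. The same holds if they are equal. Thus there are at most two windings.

For each winding, Corollary 5.4 makes the splits monotone over all these rows, even though the records were created at different times. This allows at most $|J|$ steps. ∎

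**Lemma 5.10.** *A deletion kills $\tilde O(k)$ durable records.*

*Proof.* Consider the alive certificates of durable records just before the deletion of $e$. There are three ways for one to die.

*Case 1: $e$ lies on the prefixes of some, but not all, owners.* Fix the row $x$, and colour a site red if its prefix contains $e$. We claim that only $O(\log m)$ scopes can occur.

If the path from $x$ to $e$ uses a block edge, all red sites have the same gate, which proves the claim. Otherwise a site is red exactly when its gate lies in a certain cyclic interval, by Lemma 4.4. The sibling of the scope contains gates of both colours, and hence contains an end of this interval. The claim follows again.

For each scope, apply Lemma 5.7 to the owners of all these certificates with that scope. Each certificate straddles one of $O(1)$ gaps. Lemma 5.6 gives $\tilde O(1)$ certificates per row, and $\tilde O(k)$ in total.

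*Case 2: $e$ lies on the prefixes of all owners.* Give each site $u$ the weight $d(\operatorname{head}(e),u)$. The owners of $K$ are also its unique owners for this vector, which does not depend on the row. By the proof of Lemma 5.6, only $\tilde O(m)$ pairs $(J,K)$ occur. By Lemma 5.9 they hold $\tilde O(m^2)$ alive durable records.

*Case 3: $e$ lies on a ray into $J$ from a site of $K$ or an owner.* First consider the rectangles $K\times J$ whose $e$-class is not constant. For fixed dimensions, there are $O(m+k/|J|)$ of them by $(*)$. By Lemma 5.9, and since $|J|\le m$, they hold $\tilde O(m^2+k)$ alive durable records in total.

Now let the $e$-class on $K\times J$ be constant. If these rays used $e$, then $D(v,y)$ would have the form $\alpha(v)+\beta(y)$ there. All sites of $K$ would have the same owner, which is false. So they avoid $e$, while a ray $u\to y$ from an owner $u\notin K$ uses it.

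Fix a chain of Lemma 5.6. Suppose $u$ is left of $K$, and an earlier certificate $(J',K',x)$ in the chain has the same constant $e$-class. By (9) and the chain property, $u$ is at least the first site of $K'$. So $u\to y$ lies, at both ends, between a ray of $K'\times J'$ and a ray of $K\times J$.

All three rays have the same class, and are pairwise non-crossing by Fact 4.2(c). By Fact 4.2(b) they have the same $e$-class, a contradiction. Symmetrically, if $u$ is right of $K$, no later certificate has that constant $e$-class. This leaves $O(1)$ certificates per chain, and $\tilde O(k)$ in total. ∎

**Proof of Lemma 5.2.** At the end, at most $\tilde O(km)$ durable records are alive, by Lemma 5.6. At most $\tilde O(tk)$ have died, by Lemma 5.10. At most $\tilde O((t+1)k)$ routine records were created, by Lemma 5.8. Substituting in (8) and summing over the $O(1)$ pairs of holes gives $\tilde O(km+tk+q)$. This also completes the proof of Theorem 5.1. ∎

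## A Construction of the Recursive Decomposition

We prove Lemma 4.1, assuming that $r$ exceeds a suitable constant. Add edges of infinite weight so that $G$ is biconnected and triangulated and every edge has a reverse.

Klein, Mozes and Sommer [KMS13, Section 3] compute in linear time a binary tree of connected regions with $O(1)$ holes each. A region with $\nu$ vertices is split along a simple cycle that has $O(\sqrt\nu)$ vertices and passes through each hole at most once. The levels balance vertices, boundary vertices and holes in turn, with ratio $3/4$. The tree contains a division into $O(n/r)$ regions with at most $r$ vertices and $O(\sqrt r)$ boundary vertices. These regions are our roots.

At every split, give each child its own copy of the vertices and edges of the cycle. One copy of each edge keeps its role, and the other gets infinite weight. Join the two copies of each vertex by two opposite paths, each made of three edges of weight zero. The inner vertices of these paths are ports, and their middle edges are gluing edges. An older port stays with the copy on its side of the cycle.

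This preserves planarity and distances. A boundary vertex has $O(\log n)$ ports. Each hole of a region contains a disk touching its ports, which serves as the hole of the piece.

Consider a region with $\nu$ vertices and $\beta$ boundary vertices. Its descendants three levels below have $\beta+O(\sqrt\nu)$ boundary vertices in total, and at most $3\beta/4+O(\sqrt\nu)$ each. The squares of these numbers sum to at most $7\beta^2/8+O(\nu)$. Each level below a root has $O(r)$ vertices in total, so the squares sum to $O(r)$ per level. ∎

## B Classes, FR-Dijkstra and Tables

**Proof of Fact 4.2.** (a) Cutting along the cut curves leaves a disk. So the ends and the class of a curve determine its homology class, and these determine crossing numbers. Adding a loop around a hole to one curve changes $\iota$ by $\pm1$ for each end of the other curve on that hole. Thus $\iota$ is an explicit affine function of the two classes. Sliding an end along a hole without passing the base point preserves the class, and changes $\iota$ only when it passes an end of the other curve. Finally, two parallel copies of a curve have $\iota=0$.

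(b) Close up two paths of the family with boundary arcs that avoid the base points. The resulting curve does not cross itself, and its class is the difference of the two classes. This difference has coordinates in $\{-1,0,1\}$. It vanishes exactly when one side of the curve contains no hole. One side contains the intermediate paths, and the other contains the hole along which the family is listed. This gives the interval property. Any two entries of a matrix are linked through a row and a column, which gives the last claim.

(c) Fill in the other holes and pass to the universal cover of the resulting annulus. Any lifts of the two paths are unique shortest paths whose ends do not interleave. Let $S$ and $S'$ be the sets of faces on their left. The weight of a path is the weight of the directed dual cut of its set. The cuts of $S\cap S'$ and $S\cup S'$ contain paths joining the same two pairs of ends. By submodularity of cuts and uniqueness, $S$ and $S'$ are nested. ∎

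**Proof of Lemma 4.3.** Split each matrix recursively into dyadic squares, until a square avoids the diagonal and has one class at its corners. By $(*)$ the side lengths sum to $\tilde O(N)$. By (1) every resulting square is Monge.

FR-Dijkstra computes distances in a union of nonnegative Monge matrices in time near-linear in their total number of rows and columns [FR06]. The range minimum structures it needs are built from entry access within the same bound [KMNS12; GK18, Section 3]. ∎

**Proof of Lemma 4.4.** Give $e$ the weight $\lambda$. The selected columns of row $x$ are exactly those below $e$ in the shortest path tree of $x$. By planarity they form a cyclic interval.

On each Monge square of the previous proof, find the row minima and maxima of $D(x,y)-b(y)$ by [AKMSW87]. This gives each row a column inside the interval and a column outside it, whenever they exist. Two binary searches find its ends. ∎

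**Proof of Lemma 4.5.** Tile the matrix by dyadic squares of side $\Theta(k')$, clipped at its border. Call a square *flat* if it avoids the diagonal, its corners have one class, and its corner entries satisfy (1) with equality.

In a flat square with first row $x_0$ and first column $y_0$, the Monge property forces
$$D(x,y)=D(x,y_0)+D(x_0,y)-D(x_0,y_0).$$
The same identity holds for crossing numbers with cut curves. Indeed, exchanging the two crossing paths produces shortest paths, which are unique. So it suffices to store the first row and column. Non-flat squares are split recursively.

Let the potential be the sum of the sides of the non-flat squares. It is always $O(kk')$. After deleting $e$, rebuild top-down only the squares that meet its band, recognizing them by range searching. This costs $\tilde O(k)$, plus $\tilde O(\sigma)$ for every such square of side $\sigma$ that is non-flat afterwards.

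A square meeting the band was flat beforehand if it avoided the diagonal and had constant $e$-class, since all its paths then used $e$. By $(*)$, the previously non-flat squares meeting the band have total side $\tilde O(k)$. This bounds both their rebuilding cost and the loss of potential. Every other rebuilt non-flat square increases the potential by its side. The total is $\tilde O(kk'+tk)$. ∎

## C Reduction from Dynamic DDG to Decremental DDG

This appendix follows the reduction of [DPW22].

**Weight Decreases.** Suppose we have entry access to the DDGs in a tree, and an edge $e$ is lowered to weight $\lambda$. For each piece containing $e$, compute the vectors $a,b$ and the intervals of Lemma 4.4. Store the vectors, and insert the intervals into a segment tree for each row.

To read $(x,y)$, find the latest interval containing it and return the corresponding $a(x)+\lambda+b(y)$. If there is none, read the original table. A decrease takes time $\tilde O(\sqrt r)$, and a lookup takes $\tilde O(1)$.

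**Proof of Theorem 2.2.** Divide the updates to each tree into phases of length $T=\lceil r^{1/4}\rceil$. At the start of a phase, initialize Theorem 5.1 with the current weights. When an edge is updated, delete it from this decremental structure, unless its weight there is already infinite.

After each update, discard all stored decreases. Then use the procedure above to lower every edge updated in this phase to its current weight, if that is finite. This costs $\tilde O(T\sqrt r)$ per update.

A phase therefore costs $\tilde O(r+Tr^{3/4}+T^2\sqrt r)=\tilde O(r)$. The additive $\tilde O(r)$ term of a phase is charged to the previous phase, or to preprocessing for the first phase. Thus $U$ updates take total time $\tilde O(n+Ur^{3/4})$. ∎

**Proof of Theorem 2.1.** For a query, take the leaves containing the two vertices. Cover the rest of $\hat G$ by the maximal pieces disjoint from them. These are $O(n/r)$ roots and $O(\log n)$ further pieces, each with $\tilde O(\sqrt r)$ ports. Lemma 4.3, applied to their DDGs, the leaves and the gluing edges, returns the distance in time $\tilde O(n/\sqrt r)$. With $r=n^{4/5}$, updates and queries both take $\tilde O(n^{3/5})$ time. ∎
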